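\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{NN}[thm]{}
\newtheorem{df}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\nuc}{\mathrm{nuc}}
\newcommand{\omax}{\otimes_{\max}}
\newcommand{\CA}{$C^*$-algebra}

\title{AF-embedding of exact $C^*$-algebras without the UCT\\
and nuclear $KK$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

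\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a unital separable exact \CA\ which satisfies the K\"unneth formula
after tensoring with the universal UHF-algebra. We show that $A$ embeds into a
unital simple AF-algebra if and only if it has a faithful amenable tracial
state. The corresponding statement holds for crossed products of $A$ by
countable torsion free amenable groups. This applies to algebras which fail the
Universal Coefficient Theorem and are not $KK$-equivalent to any nuclear \CA.

The main theorem says that a $KK$-class between separable exact \CA s induces
isomorphisms on the $K$-theory of all minimal tensor products if and only if it
induces isomorphisms on Skandalis's nuclear $KK$-theory. Hence, for exact
algebras, the K\"unneth formula is equivalent to the Universal Coefficient
Theorem for $KK_{\nuc}$. For exact groups, we obtain a dual form of the
Baum--Connes conjecture with coefficients.
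\end{abstract}

\section{Introduction}

Pimsner \cite{Pi} determined when $C(X)\rtimes\Z$ is a subalgebra of an
AF-algebra. Crossed products of noncommutative algebras were then treated by
Brown \cite{Br1} for AF-algebras and by Matui \cite{Ma} for simple
A$\T$-algebras of real rank zero. Lin \cite{Li} proved that if $A$ is a unital
A$\T$-algebra, or a unital AH-algebra with torsion $K_1$, then $A\rtimes\Z$
embeds into a unital simple AF-algebra exactly when $A$ has a faithful invariant
tracial state. Behind these results lies the question of Blackadar and Kirchberg
\cite{BK} whether every separable exact quasidiagonal \CA\ is AF-embeddable
(\cite[Problem VIII]{STW}).

Building on \cite{TWW} and \cite{Ga1}, Schafhauser \cite{Sc2} proved that a
separable exact \CA\ with a faithful amenable trace embeds into a unital simple
AF-algebra, provided that it satisfies the Universal Coefficient Theorem (UCT).
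See \cite{Sc3} for a recent survey. For exact algebras this proviso cannot be
automatic. Skandalis \cite{Sk} showed that the UCT fails for $C^*_r(\Gamma)$
when $\Gamma$ is a cocompact lattice in $Sp(n,1)$, $n\ge2$, and the failure
persists among residually finite dimensional algebras (\cite{Da}).

The K\"unneth formula \cite{Sch} is a weaker condition. It involves only the
$K$-theory of tensor products, and it holds for Skandalis's examples
(\cite{La}, \cite{CEO}). We know of no exact \CA\ for which it fails. We show
that it suffices for AF-embedding. If $A$ is unital, separable and exact, and
$A\otimes\Q$ satisfies the K\"unneth formula, then every faithful amenable trace
on $A$ is quasidiagonal and is induced by an embedding into a unital simple
AF-algebra (\ref{AF}). Here $\Q$ is the universal UHF-algebra. Lin's criterion
follows for all actions of countable torsion free amenable groups on such
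algebras, with ``amenable'' added to the conditions on the trace (\ref{cross}).

Maps into AF-algebras are nuclear, so the relevant groups are Skandalis's
$KK_{\nuc}(A,B)$. Our main theorem identifies the information that they carry.
A $KK$-class between separable exact algebras induces isomorphisms on
$KK_{\nuc}(-,B)$ for all $B$ if and only if it induces isomorphisms on
$K_*(-\otimes D)$ for all $D$ (\ref{main}). In particular, the K\"unneth formula
is necessary as well as sufficient for computing $KK_{\nuc}(A,-)$ from
$K$-theory (\ref{KU}). For an exact group, the Baum--Connes conjecture with
coefficients becomes a statement about the action of the $\gamma$-element on
nuclear classes (\ref{BC}).

For one implication we construct a nuclear embedding of an exact algebra which
loses no $K$-theory (\ref{hull}). For the other we construct a \CA\ $C$ and an
invertible linear pencil over $A\otimes C$, and turn a null-homotopy of the
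pencil into a null-homotopy of approximately multiplicative maps. The second
construction is modelled on Alexander duality; compare \cite{KP} and \cite{WY}.
Several of the tools are classical: Higman's linearization trick, realizations
of noncommutative rational functions \cite{BR}, Sarason's lemma on
semi-invariant subspaces, and the Connes--Higson construction \cite{CH}.
Theorem \ref{oka} is an analogue of the Oka principle for commutative Banach
algebras (see \cite{BH}), and Lemma \ref{null} uses the separation argument
known in control theory as the $S$-procedure.

We do not settle the Blackadar--Kirchberg question. Our embedding theorem
assumes a faithful trace, and we do not prove the K\"unneth formula for all
exact algebras. Its proof uses Schafhauser's lifting and intertwining arguments,
and supplies the computation for which they require the UCT.

\section{Preliminaries}

\begin{NN}
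We write $A^+$ for $A$ with a new unit adjoined, $SA=C_0(0,1)\otimes A$, and
$\K$ for the compact operators. The symbols $\odot$, $\otimes$ and $\omax$
denote the algebraic, minimal and maximal tensor products. A c.p.c.\ map is a
completely positive contraction. An element $z$ of a unital \CA\ is
\emph{accretive} if $z+z^*$ is positive and invertible. Then $\|1-tz\|<1$ for
small $t>0$, so $z$ is invertible in every closed unital subalgebra
containing it.
\end{NN}

\begin{NN}\label{nucmaps}
Let $A$ be separable. We use the following facts on nuclear maps (see \cite{BO}
for the first two).

(N1) If $\phi:A\to B$ is a nuclear c.p.c.\ map, then $\phi\odot\id_D$ extends to
a c.p.c.\ map $A\otimes D\to B\omax D$.

(N2) A nuclear c.p.c.\ map $A\to B/I$ has a nuclear c.p.c.\ lift
(Choi--Effros).

(N3) A point-norm continuous family of nuclear c.p.c.\ maps $A\to B$ over a
compact space $X$ defines a nuclear map $A\to C(X,B)$. This follows by a
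partition of unity.

(N4) A map $\sigma:A\to M(B)$ is \emph{weakly nuclear} if $b^*\sigma(\cdot)b$ is
nuclear for all $b\in B$. If $A$ is exact and $B$ is separable, a weakly nuclear
c.p.c.\ map is nuclear (\cite[Proposition 3.2]{Ga2}).
\end{NN}

\begin{NN}\label{kknuc}
For separable $A$ and $B$, the group $KK_{\nuc}(A,B)$ of \cite{Sk} consists of
the homotopy classes of Kasparov cycles whose representation is weakly nuclear.
It has the following properties.

(K1) It is functorial for $KK$-classes in both variables, has six-term exact
sequences for semisplit extensions in the first variable, and equals $KK(A,B)$
if $A$ or $B$ is nuclear.

(K2) A homomorphism $A\to M(B\otimes\K)/B\otimes\K$ with a weakly nuclear
c.p.c.\ lift defines a class in $KK^1_{\nuc}(A,B)$. Every class arises in this
way, and a homotopy of such extensions does not change the class.

(K3) Suspension is an isomorphism $KK^1_{\nuc}(A,B)\to KK^1_{\nuc}(SA,SB)$.

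(K4) Tensoring with a separable $D$ defines a homomorphism
$KK_{\nuc}(A,B)\to KK(A\otimes D,B\omax D)$.
\end{NN}

\begin{df}
A separable \CA\ $A$ satisfies the \emph{K\"unneth formula} if the product
$K_*(A)\otimes K_*(D)\to K_*(A\otimes D)$ is an isomorphism for every separable
$D$ with free $K_*(D)$. This is equivalent to the usual exact sequence for all
separable $D$ (\cite{Sch}, \cite{CEO}).

We say that $A$ satisfies the \emph{nuclear UCT} if the natural maps of
\cite{RS} give, for every separable $B$, an exact sequence
$$
0\to\Ext(K_*(A),K_{*+1}(B))\to KK^*_{\nuc}(A,B)\to\Hom(K_*(A),K_*(B))\to0.
$$
\end{df}

\begin{NN}\label{cmax}
Let $\cB$ be a closed unital subalgebra of a \CA\ $C$. One writes
$C=C^*_{\max}(\cB)$ if $\cB$ generates $C$ and every unital completely
contractive homomorphism $\cB\to B(H)$ extends to a $*$-representation of $C$.
Every unital operator algebra has such a cover (\cite[2.4]{BL}).

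Let $B$ be a unital \CA. Then $B\omax C$ is the maximal cover of the closure of
$B\odot\cB$ in it. Indeed, a unital completely contractive representation of
this closure restricts to a $*$-representation of $B$. Its restriction to $\cB$
extends to $C$, and the extension commutes with $B$ because $B$ is self-adjoint.
\end{NN}

\section{Two injectivity theorems}

\begin{lem}\label{lin}
Let $C$ be a unital \CA, and let $\cS\ni1$ be a linear subspace which generates
a dense subalgebra. Suppose that $v\in M_k(\cS)$ is invertible and $[v]=0$ in
$K_1(C)$. Then, for some $m$, there is a path of invertible elements from
$v\oplus1$ to $1$ which lies in a finite dimensional subspace of $M_m(\cS)$.
\end{lem}

\begin{proof}
After enlarging $k$, there is a path $w_s$ of invertibles from $v$ to $1$ in
$M_k(C)$. Put $c_s=(1-s)v+s$. By approximation we may assume that
$w_s=c_s+\sum_j\lambda_j(s)m_j$. Here the sum is finite,
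$\lambda_j\in C_0(0,1)$, and each $m_j$ is a product of elements of $M_k(\cS)$.

A product $y_1\cdots y_l$ is the upper right block of $(1-N)^{-1}$, where $N$
has $y_1,\dots,y_l$ on the superdiagonal and is zero elsewhere. Hence
$w_s=c_s+p_s(1-N)^{-1}q$, where $N$ is strictly block upper triangular over
$\cS$, $p_s$ and $q$ are scalar matrices, and $p_0=p_1=0$. The matrix
$$
\begin{pmatrix}c_s&-p_s\\ q&1-N\end{pmatrix}
$$
has Schur complement $w_s$, so it is invertible. At $s=0,1$ it stays invertible
when $(q,N)$ is replaced by $(tq,tN)$, $0\le t\le1$. Concatenate the three
paths.
\end{proof}

\begin{thm}\label{hull}
Let $A$ be a separable exact \CA. There are a separable \CA\ $\widehat A$ and a
nuclear homomorphism $j:A\to\widehat A$ such that
$$
(j\otimes\id)_*:K_*(A\otimes D)\to K_*(\widehat A\omax D)
$$
is injective for every separable \CA\ $D$.
\end{thm}

\begin{proof}
For a unital inclusion $E\subset N$, let $C^*(N;E)$ be the universal \CA\
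generated by the range of a unital completely positive map $\Phi$ on $N$ which
is multiplicative on $E$ (compare \cite{KW}). Then $\Phi$ is an $E$-bimodule
map. It is completely isometric, since $\id_N$ is one such map. We claim that
$K_1(E)\to K_1(C^*(N;E))$ is injective.

Suppose first that $x\in M_m(N)$ and that $\Phi(x)$ is invertible. We show that
$z^*x$ is accretive for some $z\in M_m(E)$. If not, the Hahn--Banach theorem
gives a state of $M_m(N)$ which vanishes on the subspace $M_m(E)x$. Its GNS
representation comes from a representation of $N$ on some $H$, with cyclic
vector $\xi=(\xi_1,\dots,\xi_m)\in H^m$. Let $H_0$ be the closed span of the
sets $E\xi_i$. Compression to $H_0$ is unital, completely positive and
multiplicative on $E$, so it defines a representation of $C^*(N;E)$. Since
$\langle x\xi,z\xi\rangle=0$ for all $z\in M_m(E)$, the image of $\Phi(x)$
annihilates $\xi$. This is a contradiction.

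Now let $v$ be an invertible matrix over $E$ whose class vanishes in
$K_1(C^*(N;E))$. By \ref{lin} there is a path $x_s\in M_m(N)$ from $v\oplus1$ to
$1$ with each $\Phi(x_s)$ invertible. The condition that $z^*x_s$ be accretive
is convex in $z$ and open in $s$. A partition of unity therefore gives a path
$z_s\in M_m(E)$ from $v\oplus1$ to $1$ with each $z_s^*x_s$ accretive. Then
$\Phi(z_s)^*\Phi(x_s)=\Phi(z_s^*x_s)$ is invertible. So $\Phi(z_s)$ is
invertible, and hence $z_s$ is invertible in $M_m(E)$. This proves the claim.

By Kirchberg's embedding theorem \cite{KPh}, we may regard $A^+$ as a unital
subalgebra of $N=\mathcal O_2$. Put $\widehat A=C^*(N;A^+)$ and $j=\Phi|_A$.
Since $j$ factors through $N$ by completely positive maps, it is nuclear. In
$C^*(N\otimes D^+;A^+\otimes D^+)$ the images of $N\otimes1$ and $1\otimes D^+$
commute. So the canonical map from $A\otimes D$ to this algebra factors through
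$j\otimes\id$. That map is injective on $K_1$, by the claim and because
$K_1(A\otimes D)$ is a direct summand of $K_1(A^+\otimes D^+)$. For $K_0$,
replace $D$ by $SD$.
\end{proof}

\begin{thm}\label{oka}
Let $\cB$ be a unital operator algebra and let $C=C^*_{\max}(\cB)$.

{\rm(1)} An element of $M_k(\cB)$ which is invertible in $M_k(C)$ is invertible
in $M_k(\cB)$.

{\rm(2)} The map $K_1(\cB)\to K_1(C)$ is injective.
\end{thm}

\begin{proof}
Let $V\subset M_k(\cB)$ be a linear subspace with no accretive element. We first
show:

$(*)$ There are a representation $\rho$ of $C$ on some $H_0$ and a unit vector
$\xi\in H_0^k$ such that $\langle\rho(Z)\xi,\xi\rangle=0$ for all $Z\in V$, and
the entries of $\xi$ form a cyclic set both for $\rho(\cB)$ and for
$\rho(\cB)^*$.

By the Hahn--Banach theorem, some state of $M_k(C)$ vanishes on $V$. It is given
by a representation of $C$ on $H$ and a vector $\xi\in H^k$. Let $H_1$ be the
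closed span of the sets $\cB\xi_i$, and put
$$
H_2=\{\eta\in H_1:\langle b\eta,\xi_i\rangle=0
\text{ for all }b\in\cB\text{ and all }i\}.
$$
Both spaces are $\cB$-invariant, and each $\xi_i$ lies in $H_0=H_1\ominus H_2$.
Compression to $H_0$ is a unital completely contractive homomorphism on $\cB$.
Its extension $\rho$ to $C$ satisfies $(*)$.

(1) Let $u$ be such an element. If $V=uM_k(\cB)$ had no accretive element, then
$(*)$ would give $\rho(u)^*\xi=0$, which is impossible. So $u$ has a right
inverse in $M_k(\cB)$.

(2) Let $a,b\in M_m(\cB)$, and suppose that $a+b^*$ is invertible in $M_m(C)$.
Consider
$$
V=\Big\{Z\in M_{2m}(\cB):(1,-b)\,Z\binom1a=0\Big\}.
$$
It contains $\binom b1y$ and $y'(-a,1)$ for all matrices $y,y'$ over $\cB$ of
the appropriate sizes. Suppose that $V$ has no accretive element, and write
$\xi=(\xi',\xi'')$ in $(*)$. The two cyclicity conditions give
$$
\rho(b)^*\xi'+\xi''=0\quad\text{and}\quad\xi''=\rho(a)\xi'.
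$$
Thus $\rho(a+b^*)\xi'=0$, and so $\xi=0$, a contradiction. Hence $V$ contains an
accretive $Z$. Write $Z\binom1a=\binom b1u$ with $u\in M_m(\cB)$. Then
\begin{equation}\label{acc}
(a+b^*)^*u=\binom1a^{\!*}Z\binom1a\quad\text{is accretive.}
\end{equation}
By (1), $u$ is invertible in $M_m(\cB)$.

Now let $v$ be an invertible matrix over $\cB$ with $[v]=0$ in $K_1(C)$. By
\ref{lin} there is a path of invertibles $a_s+b_s^*$ from $v\oplus1$ to $1$,
with $a_s,b_s\in M_m(\cB)$ continuous in $s$. The entries of $b_0$ and $b_1$ lie
in $\cB\cap\cB^*$. Subtracting $(1-s)b_0+sb_1$ from $b_s$ and adding its adjoint
to $a_s$, we may assume that $b_0=b_1=0$.

Apply the previous paragraph to $C([0,1],\cB)$, as \ref{cmax} permits. We obtain
a path $u_s$ of invertibles in $M_m(\cB)$ satisfying (\ref{acc}). For $s=0,1$
and $0\le t\le1$, the element $a_s^*((1-t)a_s+tu_s)$ is accretive. By (1), the
segment from $a_s$ to $u_s$ consists of invertibles of $M_m(\cB)$. Therefore
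$[v]=[u_0]=[u_1]=0$ in $K_1(\cB)$.
\end{proof}

\section{Linear pencils}

In this section and the next, $A=SA_0$ for a non-zero separable \CA\ $A_0$. Fix
a dense sequence $x_1,x_2,\dots$ in the self-adjoint part of the unit ball of
$A$.

Suspensions are quasidiagonal \cite{Vo}. So there are a faithful representation
$\pi$ of $A$ on a separable Hilbert space $H$, and finite rank projections
$P_m\uparrow1$ with $\|[P_m,\pi(a)]\|\to0$ for all $a\in A$. We take $\pi$ to
contain the zero representation, and extend it to a faithful unital
representation of $A^+$. Put $\theta_m(a)=P_m\pi(a)P_m\in B(P_mH)$.

\begin{df}
A nuclear c.p.c.\ map $\phi:A\to B$ is an \emph{$n$-map} if
$$
\Big\|\sum_{i=1}^n\big(\phi(x_i^2)-\phi(x_i)^2\big)\Big\|<\frac1n.
$$
\end{df}

An $(n+1)$-map is an $n$-map, finite direct sums of $n$-maps are $n$-maps, and
$\theta_m$ is an $n$-map for large $m$. By the Schwarz inequality, an $n$-map
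satisfies $\|\phi(x_ia)-\phi(x_i)\phi(a)\|\le n^{-1/2}\|a\|$ for $i\le n$.
Together with (N1), this gives the following.

\begin{NN}\label{mult}
Let $D$ be a \CA, let $Y\subset A\otimes D$ be compact and let $\delta>0$. There
is $n$ such that, for every $B$ and every $n$-map $\phi:A\to B$, the map
$\phi\otimes\id:A\otimes D\to B\omax D$ is multiplicative on $Y$ to within
$\delta$.
\end{NN}

\begin{NN}\label{flip}
Let $\kappa$ be the automorphism of $A$ which reverses the interval, and put
$\theta^-=\theta\circ\kappa$. There is a path of homomorphisms $h_s:A\to M_2(A)$
from $\id\oplus\kappa$ to $0$. Apply \ref{mult} to the elements $h_s(x_i)$. It
follows that for each $n$ there is $n'\ge n$ with this property: if $\theta$ is
an $n'$-map, then $(\theta\otimes\id)\circ h_s$ is a path of $n$-maps from
$\theta\oplus\theta^-$ to $0$.
\end{NN}

\begin{NN}\label{test}
Fix $n$ for the rest of this section, and put $R=6n(2n+3)$. Call an $n$-tuple
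$d'$ of operators on a separable Hilbert space \emph{admissible} if
$\|d_i'\|\le R$ for all $i$, and $1-\sum_i\pi(x_i)\otimes d'_i$ has an inverse
of norm at most $R$. Let $d=(d_1,\dots,d_n)$ be the direct sum of
representatives of all admissible tuples, and let $U=C^*(1,d)$. Each admissible
tuple defines a representation of $U$. The zero tuple defines a character
$\chi$.

For an $n$-tuple $X$ in a unital \CA, and for a map $\phi$ defined on $A$, put
$$
L_X=1-\sum_{i=1}^nX_i\otimes d_i,\qquad
\phi(x)=(\phi(x_1),\dots,\phi(x_n)),\qquad L_\phi=L_{\phi(x)}.
$$
The projections $P_m\otimes1$ asymptotically commute with $L_\pi$ and its
inverse. So we can choose $m_0$ such that, for all $m\ge m_0$, $\theta_m$ is an
$n'$-map and $L_{\theta_m}$ has an inverse of norm at most $2R$.

Let $\cD_0\subset U$ be the unital algebra generated by the $d_i$ and the matrix
entries of $L_{\theta_m}^{-1}$, $m\ge m_0$. No adjoints are included. Let $\cD$
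be its closure, and put
$$
C=C^*_{\max}(\cD).
$$
This is a separable \CA. Every representation of $U$ restricts to $\cD$, and so
gives a representation of $C$. From now on the $d_i$ are regarded as elements of
$C$.
\end{NN}

\begin{lem}\label{Linv}
The element $L=1-\sum_ix_i\otimes d_i$ is invertible in $A^+\otimes C$.
\end{lem}

\begin{proof}
Represent $C$ faithfully. Since $\cD\to C$ is completely isometric, the
operators $1-\sum_iP_m\pi(x_i)P_m\otimes d_i$ have inverses of norm at most $2R$
for $m\ge m_0$. They converge $*$-strongly to $L_\pi$. Hence $L_\pi$ and
$L_\pi^*$ are bounded below.
\end{proof}

Call a tuple $Y$ of scalar matrices \emph{elementary} if it is block upper
triangular and each diagonal block is either $0$ or $\theta_m(x)$ with
$m\ge m_0$. For such $Y$, the pencil $L_Y$ is invertible over $\cD$.

\begin{lem}\label{real}
Every $r\in\cD_0$ with $\chi(r)=0$ has the form
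$(\sum_i\gamma_i\otimes d_i)L_Y^{-1}\beta$, where $Y$ is elementary, the
$\gamma_i$ are scalar rows and $\beta$ is a scalar column.
\end{lem}

\begin{proof}
Consider the elements $\gamma L_Y^{-1}\beta$, with $Y$ elementary, $\gamma$ a
scalar row and $\beta$ a scalar column. They include the constants and the
entries of $L_{\theta_m}^{-1}$. They include $d_i$: take $Y_i=e_{12}\in M_2$ and
$Y_j=0$ for $j\ne i$. They are closed under linear combinations, by taking
direct sums. They are closed under products, because
$$
\gamma L_Y^{-1}\beta\cdot\gamma'L_{Y'}^{-1}\beta'
=(\gamma,0)\,L_{Y''}^{-1}\binom{\beta\gamma'\beta'}{\beta'},
\qquad
Y_i''=\begin{pmatrix}Y_i&\beta\gamma'Y_i'\\0&Y_i'\end{pmatrix}.
$$
So every $r\in\cD_0$ has this form. If $\chi(r)=\gamma\beta=0$, then
$r=\gamma(1-L_Y)L_Y^{-1}\beta$, and we take $\gamma_i=\gamma Y_i$.
\end{proof}

\begin{prop}\label{pencil}
Let $B$ be a unital \CA\ and let $X\in M_N(B)^n$. Suppose that $L_X$ is
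invertible over $B\omax C$ and that $[L_X]=0$ in $K_1(B\omax C)$. Then there are
a finite direct sum $\theta$ of zero maps and maps $\theta_m$, $m\ge m_0$, and a
path of tuples $X(s)$ of matrices over $B$, such that
$$
X(0)=X\oplus\theta(x),\qquad X(1)=0\oplus\theta(x),
$$
and every $L_{X(s)}$ is invertible over $B\omax C$.
\end{prop}

\begin{proof}
Let $\cB$ be the closure of $B\odot\cD$ in $B\omax C$. We may add a zero summand
to $X$, since it can be absorbed into $\theta$. By \ref{cmax} and \ref{oka}, we
may then assume that there is a path $f_s$ of invertibles in $M_N(\cB)$ from
$L_X$ to $1$. Multiplying by $(\id\otimes\chi)(f_s)^{-1}$, we arrange that
$(\id\otimes\chi)(f_s)=1$. By approximation we may further assume that
$$
f_s=L_{(1-s)X}+\sum_jb_j(s)\otimes r_j,
$$
where the sum is finite, $b_j\in C_0((0,1),M_N(B))$ and
$r_j\in\cD_0\cap\ker\chi$.

Apply \ref{real} to each $r_j$ and take $N$ copies of the direct sum. This gives
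$$
f_s=L_{(1-s)X}+\Gamma L_Y^{-1}\beta_s .
$$
Here $Y$ is elementary, $\Gamma=\sum_i\Gamma_i\otimes d_i$ with scalar matrices
$\Gamma_i$, and $\beta_s$ is a path of matrices over $B$ with
$\beta_0=\beta_1=0$. Put
$$
W_s=\begin{pmatrix}1&0\\-\beta_s&1\end{pmatrix}
\begin{pmatrix}L_{(1-s)X}&-\Gamma\\ \beta_s&L_Y\end{pmatrix}.
$$
The second factor has Schur complement $f_s$, so $W_s$ is invertible. It is
affine in $d$ with constant term $1$, so it is the pencil of a tuple of matrices
over $B$.

At $s=0$ and $s=1$ this tuple is block upper triangular. Its first diagonal
block is $X$ and $0$ respectively, and the other diagonal blocks are those of
$Y$. Scaling the off-diagonal blocks to zero preserves invertibility and
completes the path.
\end{proof}

\begin{NN}\label{cone}
Let $B$ be unital and let $X\in B^n$. For a nuclear completely positive map
$\psi:A^+\to B$, put
$$
\Delta_X(\psi)=\frac1n\psi(1)-\sum_{i=1}^n
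\big(\psi(x_i^2)-\psi(x_i)X_i-X_i^*\psi(x_i)+X_i^*\psi(1)X_i\big).
$$
Let $\mathcal C(X)$ be the set of those $\psi$ for which $\Delta_X(\psi)$ is
positive and invertible. This set is convex, since $\Delta_X$ is linear.

Each term of the sum is positive. So $g=\psi(1)$ is invertible whenever
$\psi\in\mathcal C(X)$. Define $\hat\psi(a)=g^{-1/2}\psi(a)g^{-1/2}$ for
$a\in A$. Conjugating the $i$-th term by $g^{-1/2}$ gives
$$
\hat\psi(x_i^2)-\hat\psi(x_i)^2+\big|\hat\psi(x_i)-g^{1/2}X_ig^{-1/2}\big|^2 .
$$
Hence $\hat\psi$ is an $n$-map. Conversely, if $\phi$ is an $n$-map, then its
unital extension $\phi^+$ lies in $\mathcal C(\phi(x))$, and
$\widehat{\phi^+}=\phi$.
\end{NN}

\begin{lem}\label{null}
Let $B$ be a unital separable \CA\ and let $X\in B^n$. If $L_X$ is invertible in
$B\omax C$, then $\mathcal C(X)\ne\emptyset$.
\end{lem}

\begin{proof}
Suppose not. Then the convex cone of all $\Delta_X(\psi)$ misses the open cone
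of positive invertible elements. So there is a state $\omega$ of $B$ with
$\omega(\Delta_X(\psi))\le0$ for all $\psi$. Let $B$ act on the GNS space $K$,
with cyclic vector $\xi$.

Put $\zeta=(\xi,X_1\xi,\dots,X_n\xi)\in K^{n+1}$ and $G=\overline{B\zeta}$. Let
$T_0,\dots,T_n:G\to K$ be the coordinate maps. They intertwine the actions of
$B$, and so do their adjoints. Moreover $\sum_{i=0}^nT_i^*T_i=1$.

For a finite sum $V=\sum_ke_k\otimes b_k\in H\odot B$, the map
$\psi(a)=V^*(\pi(a)\otimes1)V$ factors through a matrix algebra. Put
$\eta=\sum_ke_k\otimes b_k\zeta$. Then $(1\otimes T_0)\eta=V\xi$ and
$(1\otimes T_i)\eta=VX_i\xi$. So the inequality $\omega(\Delta_X(\psi))\le0$
reads
$$
\Sigma:=\sum_{i=1}^n\|(\pi(x_i)\otimes T_0-1\otimes T_i)\eta\|^2
\ \ge\ \frac1n\|(1\otimes T_0)\eta\|^2 .
$$
Such vectors $\eta$ are dense in $H\otimes G$. Since $\|x_i\|\le1$,
$$
\|\eta\|^2=\sum_{i=0}^n\|(1\otimes T_i)\eta\|^2
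\le(2n+1)\|(1\otimes T_0)\eta\|^2+2\Sigma\le n(2n+3)\Sigma .
$$
Thus the column $c=(\pi(x_i)\otimes T_0-1\otimes T_i)_{i=1}^n$ satisfies
$q:=c^*c\ge6/R$. Consequently
$$
M=\begin{pmatrix}0&c^*\\c&-1\end{pmatrix}
\quad\text{has inverse}\quad
\begin{pmatrix}q^{-1}&q^{-1}c^*\\cq^{-1}&cq^{-1}c^*-1\end{pmatrix},
$$
and $\|M^{-1}\|\le R/6+(R/6)^{1/2}+1\le R/2$.

Write $M=1\otimes M_0+\sum_i\pi(x_i)\otimes M_i$, with operators $M_i$ on
$G\oplus K^n$. Then $\|M_0\|\le2$, and $\|M_i\|\le1$ for $i\ge1$. Since $\pi$
contains the zero representation, $M_0$ is a direct summand of $M$. So
$\|M_0^{-1}\|\le R/2$. Put $d_i'=-M_0^{-1}M_i$. Then
$$
1-\sum_i\pi(x_i)\otimes d_i'=(1\otimes M_0^{-1})M,
$$
and $d'$ is admissible.

The $d_i'$ and their adjoints commute with $B$. We therefore obtain a
representation of $B\omax C$ on $G\oplus K^n$, in which $L_X$ acts as
$M_0^{-1}(M_0+\sum_iX_iM_i)$. This operator annihilates $(\zeta,0)$, because
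$X_iT_0\zeta=X_i\xi=T_i\zeta$ for all $i$. This contradicts the invertibility of
$L_X$.
\end{proof}

\section{A uniqueness theorem}

Denote by $\cX_n(B)$ the space of $n$-maps $A\to B\otimes\K$, with the
point-norm topology.

\begin{thm}\label{uniq}
Suppose that $K_1(A\otimes D)=0$ for every separable \CA\ $D$. Then for every
$n$ there is $l\ge n$ such that, for every unital separable \CA\ $B$, each
element of $\cX_l(B)$ is connected to $0$ in $\cX_n(B)$.
\end{thm}

\begin{proof}
Let $C$ be the algebra constructed in \ref{test} for this $n$. By \ref{Linv} and
the hypothesis, there is a path $w_s$ of invertibles in $1+M_k(A\otimes C)$ from
$L\oplus1$ to $1$. Apply \ref{mult} to the entries of $w_s-1$ and $w_s^{-1}-1$.
We obtain $l\ge n$ such that $(\phi^+\otimes\id)(w_s)$ is invertible for every
$l$-map $\phi$ and every $s$.

Let $\phi\in\cX_l(B)$. For large $N$, the segment from $\phi$ to its compression
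to $M_N(B)$ lies in $\cX_l(B)$. So we may assume that $\phi$ takes values in
$M_N(B)$. Then $L_\phi$ is invertible over $B\omax C$, and its $K_1$-class is
zero.

Let $\theta$ and $X(s)\in M_{N'}(B)^n$ be given by \ref{pencil} for
$X=\phi(x)$. Apply \ref{null} to the algebra $C([0,1],M_{N'}(B))$. This gives a
continuous path $\psi_s\in\mathcal C(X(s))$. By \ref{cone},
$$
(\phi\oplus\theta)^+\in\mathcal C(X(0))\quad\text{and}\quad
(0\oplus\theta)^+\in\mathcal C(X(1)).
$$
Join these two maps to $\psi_0$ and $\psi_1$ by segments, and normalize as in
\ref{cone}. The result is a path of $n$-maps from $\phi\oplus\theta$ to
$0\oplus\theta$.

Finally, $\theta$ is an $n'$-map. By \ref{flip} we have, within $\cX_n(B)$,
$$
\phi\ \sim\ \phi\oplus\theta\oplus\theta^-\ \sim\
0\oplus\theta\oplus\theta^-\ \sim\ 0 .\qedhere
$$
\end{proof}

\begin{cor}\label{ray}
Keep the hypothesis of \ref{uniq}, and let $B$ be unital and separable. Let
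$\phi_t:A\to B\otimes\K$, $0<t<1$, be a continuous family of nuclear c.p.c.\
maps which is asymptotically multiplicative as $t\to1$. Then there is a
continuous family $\phi_{s,t}$, $0\le s\le1$, of nuclear c.p.c.\ maps with
$\phi_{0,t}=\phi_t$ and $\phi_{1,t}=0$, which is asymptotically multiplicative
as $t\to1$, uniformly in $s$.
\end{cor}

\begin{proof}
By (N3), a loop in $\cX_l(B)$ is an element of $\cX_l(C(\T,B))$. So \ref{uniq}
gives integers $n_1<n_2<\cdots$ with two properties. Every point of
$\cX_{n_{j+1}}(B)$ is connected to $0$ in $\cX_{n_j}(B)$, and every loop in
$\cX_{n_{j+1}}(B)$ bounds a disc in $\cX_{n_j}(B)$.

Choose $t_j\uparrow1$ such that $\phi_t\in\cX_{n_{j+2}}(B)$ for $t\ge t_j$.
Define $s\mapsto\phi_{s,t_j}$ to be a path from $\phi_{t_j}$ to $0$ in
$\cX_{n_{j+1}}(B)$. The family is now defined on the boundary of each rectangle
$[0,1]\times[t_j,t_{j+1}]$, where it is a loop in $\cX_{n_{j+1}}(B)$. Fill the
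rectangle in $\cX_{n_j}(B)$. For $t\le t_1$, extend using the convexity of the
set of nuclear c.p.c.\ maps.
\end{proof}

\section{The K\"unneth formula and nuclear $KK$-theory}

\begin{thm}\label{vanish}
For a separable exact \CA\ $A_0$ the following are equivalent:

{\rm(1)} $K_*(A_0\otimes D)=0$ for every separable \CA\ $D$;

{\rm(2)} $KK^*_{\nuc}(A_0,B)=0$ for every separable \CA\ $B$.
\end{thm}

\begin{proof}
Assume (2). The map $j$ of \ref{hull} has zero class in
$KK_{\nuc}(A_0,\widehat{A_0})$. By (K4), $(j\otimes\id)_*$ vanishes on
$K_*(A_0\otimes D)$. It is also injective, so (1) holds.

Assume (1). Then $A=SA_0$ satisfies the hypothesis of \ref{uniq}. By (K1) it
suffices to show that $KK^1_{\nuc}(A_0,B)=0$ for unital $B$. Put
$E=B\otimes\K$. By (K2) and (N4), a class $y$ in this group is given by a
nuclear c.p.c.\ map $\sigma:A_0\to M(E)$ which is multiplicative modulo $E$.

Choose a norm continuous approximate unit $(u_t)_{0\le t<1}$ of $E$, with
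$u_0=0$, which is quasicentral for $\sigma(A_0)$ as $t\to1$. Put
$$
I=C_0([0,1]\times(0,1),E),\qquad v(s,t)=(1-s)u_t+st .
$$
Each $v(s,t)$ is a scalar modulo $E$. As $t\to0$, we have $v\to0$ in norm. As
$t\to1$, we have $v\to1$ strictly and $\|[v,\sigma(a)]\|\to0$. All these limits
are uniform in $s$. It follows that, for $f\in C_0(0,1)$ and $a,b\in A_0$, the
elements
$$
[f(v),\sigma(a)]\quad\text{and}\quad f(v)\big(\sigma(ab)-\sigma(a)\sigma(b)\big)
$$
lie in $I$. So $f\otimes a\mapsto f(v)\sigma(a)$ defines a homomorphism
$\beta:A\to M(I)/I$.

Let $g_j\in C_c(0,1)$ be finitely many positive functions with small supports,
whose sum is at most $1$ and equals $1$ on a large interval. Choose $\lambda_j$
in the support of $g_j$. The maps
\begin{equation}\label{approx}
F\mapsto\sum_jg_j(v)^{1/2}\sigma(F(\lambda_j))g_j(v)^{1/2},
\qquad F\in C_0((0,1),A_0),
\end{equation}
are nuclear and c.p.c. Modulo $I$ they approximate $\beta$ in the point-norm
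topology. So $\beta$ is nuclear. By (N2) and (K2), its restrictions $\beta_0$
and $\beta_1$ to $s=0$ and $s=1$ have the same class in $KK^1_{\nuc}(A,SB)$. The
class of $\beta_1$ is the suspension of $y$.

At $s=0$ the maps (\ref{approx}) are nuclear maps into the algebra of bounded
continuous functions $(0,1)\to E$ which vanish at $0$. By (N2), $\beta_0$ has a
nuclear c.p.c.\ lift $(\phi_t)_{0<t<1}$ into this algebra. Let $\phi_{s,t}$ be
given by \ref{ray}. Multiply it by a continuous function $(0,1)\to[0,1]$ of $t$
which is $0$ near $0$ and $1$ near $1$. We obtain a c.p.c.\ map $A\to M(I)$. It
is weakly nuclear by (N3), and it is multiplicative modulo $I$. It is a homotopy
from $\beta_0$ to $0$. Thus the suspension of $y$ is zero, and $y=0$ by (K3).
\end{proof}

\begin{thm}\label{main}
Let $A$ and $A'$ be separable exact \CA s and let $y\in KK(A,A')$. The following
are equivalent:

{\rm(1)} $y$ induces an isomorphism $K_*(A\otimes D)\to K_*(A'\otimes D)$ for
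every separable $D$;

{\rm(2)} $y$ induces an isomorphism $KK^*_{\nuc}(A',B)\to KK^*_{\nuc}(A,B)$ for
every separable $B$.
\end{thm}

\begin{proof}
Represent $y$ by a semisplit extension $0\to A'\otimes\K\to N\to SA\to0$. Then
$N$ is exact, and the extension stays exact and semisplit after tensoring with
$D$. In the six-term sequences for $K_*(-\otimes D)$ and $KK^*_{\nuc}(-,B)$, the
boundary maps are products with $y$, up to sign. So (1) and (2) are conditions
(1) and (2) of \ref{vanish} for $N$.
\end{proof}

\begin{thm}\label{KU}
A separable exact \CA\ satisfies the K\"unneth formula if and only if it
satisfies the nuclear UCT.
\end{thm}

\begin{proof}
Let $A$ be the algebra. By \cite{RS} there are a separable commutative \CA\ $P$
and a class $y\in KK(P,A)$ which induces an isomorphism on $K$-theory. The
algebra $P$ satisfies the K\"unneth formula and the UCT, and
$KK_{\nuc}(P,-)=KK(P,-)$.

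By naturality, $A$ satisfies the nuclear UCT if and only if $y$ satisfies
\ref{main}(2). Likewise, $A$ satisfies the K\"unneth formula if and only if $y$
satisfies \ref{main}(1) for all $D$ with free $K$-theory. Up to suspension and
stabilization, every separable $D$ is the ideal in a semisplit extension whose
other two terms have free $K$-theory (\cite{Sch}). By the five lemma, the
restriction on $D$ can therefore be dropped. Now apply \ref{main}.
\end{proof}

A countable exact group $G$ has a $\gamma$-element (\cite{Oz}, \cite{Tu}). For a
separable $G$-algebra $A$, it descends to an idempotent
$\gamma_A\in KK(A\rtimes_rG,A\rtimes_rG)$. The Baum--Connes conjecture holds
with coefficients in $A$ exactly when $\gamma_A$ acts as the identity on
$K_*(A\rtimes_rG)$.

\begin{cor}\label{BC}
Let $G$ be a countable exact group and let $A$ be a separable exact
$G$-$C^*$-algebra. The following are equivalent:

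{\rm(1)} $G$ satisfies the Baum--Connes conjecture with coefficients in
$A\otimes D$ for every separable $D$ with the trivial action;

{\rm(2)} $\gamma_A$ acts as the identity on $KK^*_{\nuc}(A\rtimes_rG,B)$ for
every separable $B$.
\end{cor}

\begin{proof}
The algebra $A\rtimes_rG$ is exact, and
$\gamma_{A\otimes D}=\gamma_A\otimes1_D$. An idempotent acts bijectively only if
it acts as the identity. Apply \ref{main} to $\gamma_A$.
\end{proof}

\section{AF-embeddings and crossed products}

\begin{NN}\label{schaf}
Let $F$ be a unital simple $\Q$-stable AF-algebra with a unique trace, and let
$$
0\to J_F\to F_\omega\to\mathcal R^\omega\to0
$$
be its trace-kernel extension. Then $K_1(J_F)=0$ and $K_0(J_F)$ is divisible.
Groups with coefficients in $J_F$ are understood as limits over its separable
subalgebras. For a countable first variable, $\Hom$ and $\Ext$ commute with
these limits (\cite[Proposition 1.11]{Sc2}).

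Let $A$ be a unital separable exact \CA\ with a faithful amenable tracial state
$\tau$. Schafhauser's arguments prove the following two statements.

(a) (\cite{Sc1}) There is a nuclear trace preserving homomorphism
$A\to\mathcal R^\omega$. Pulling back the trace-kernel extension of $\Q$ along
it gives a class in $KK^1_{\nuc}(A,J_{\Q})$. If this class is zero, then $\tau$
is quasidiagonal.

(b) (\cite[Sections 4 and 5]{Sc2}) Suppose that $\tau$ is quasidiagonal and that
$KK_{\nuc}(A,J_F)\to\Hom(K_0(A),K_0(J_F))$ is bijective. Then every unital trace
preserving homomorphism $K_0(A)\to K_0(F)$ is induced by a unital trace
preserving embedding $A\to F$.

In \cite{Sc1} and \cite{Sc2} the theorems are stated under the UCT, which serves
to verify the conditions on $KK_{\nuc}$ in (a) and (b). For (b), this separation
is set out in \cite[Sections 3 and 4]{Sc3}.
\end{NN}

\begin{thm}\label{AF}
Let $A$ be a unital separable exact \CA\ such that $A\otimes\Q$ satisfies the
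K\"unneth formula. Then $A$ embeds unitally into a simple AF-algebra if and only
if it has a faithful amenable tracial state.

Moreover, every such state $\tau$ is quasidiagonal, and there is a unital trace
preserving embedding of $(A,\tau)$ into a simple AF-algebra with a unique
tracial state.
\end{thm}

\begin{proof}
A tracial state on a unital simple AF-algebra is faithful and amenable, and so
is its restriction to a unital subalgebra.

Conversely, let $\tau$ be faithful and amenable. We may replace $A$ by
$A\otimes\Q$ and $\tau$ by its product with the trace of $\Q$. By \ref{KU}, $A$
then satisfies the nuclear UCT. Since $K_1(J_F)=0$ and $K_0(J_F)$ is divisible,
passing to the limit over separable subalgebras gives
$$
KK^i_{\nuc}(A,J_F)\cong\Hom(K_i(A),K_0(J_F)),\qquad i=0,1,
$$
for every $F$ as in \ref{schaf}.

The class in \ref{schaf}(a) corresponds to the boundary map
$K_1(A)\to K_0(J_{\Q})$. This map factors through $K_1(\mathcal R^\omega)=0$. So
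the class vanishes, and $\tau$ is quasidiagonal.

Let $F$ be the unital simple AF-algebra whose ordered $K_0$-group is the
rational span of $\tau(K_0(A))$ in $\mathbb R$, with order unit $1$. It is
$\Q$-stable and has a unique trace. Apply \ref{schaf}(b) to the map
$K_0(A)\to K_0(F)$ induced by $\tau$.
\end{proof}

\begin{cor}\label{cross}
Let $A$ be as in \ref{AF}, and let a countable torsion free amenable group $G$
act on $A$. Then $A\rtimes G$ embeds unitally into a simple AF-algebra if and
only if $A$ has a faithful amenable $G$-invariant tracial state.
\end{cor}

\begin{proof}
Necessity follows by restricting a trace. For sufficiency, note that
$A\rtimes G$ is exact. By \cite{HK}, $G$ satisfies the Baum--Connes conjecture
with coefficients. Since $G$ is torsion free, the K\"unneth formula passes from
$A\otimes\Q$ to $(A\otimes\Q)\rtimes G=(A\rtimes G)\otimes\Q$ by \cite{CEO}.

Let $\tau$ be a faithful amenable invariant trace on $A$. Its composition with
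the canonical expectation is a faithful trace on $A\rtimes G$, whose GNS von
Neumann algebra is $\pi_\tau(A)''\rtimes G$. A trace on an exact \CA\ is
amenable exactly when its GNS von Neumann algebra is injective (\cite{Br2}).
Injectivity passes to crossed products by amenable groups. So \ref{AF} applies
to $A\rtimes G$.
\end{proof}

\begin{exm}
The following construction is of the kind used in \cite{Da}. Let $\Gamma$ be a
cocompact lattice in $Sp(n,1)$, $n\ge2$. Then $C^*_r(\Gamma)$ is exact and is
not $KK$-equivalent to a nuclear \CA\ (\cite{Sk}). It satisfies the K\"unneth
formula by \cite{La} and \cite{CEO}.

Take any asymptotically multiplicative and asymptotically isometric sequence of
c.p.c.\ maps $SC^*_r(\Gamma)\to M_{k(m)}$. It defines a semisplit extension
$$
0\to\bigoplus_mM_{k(m)}\to E\to SC^*_r(\Gamma)\to0,
\qquad E\subset\prod_mM_{k(m)}.
$$
The algebra $E^+$ is exact and residually finite dimensional, so it has a
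faithful amenable trace. By the six-term sequences it satisfies the K\"unneth
formula. It is not $KK$-equivalent to a nuclear \CA, since otherwise
$C^*_r(\Gamma)$ would be. In particular, it fails the UCT.

By \ref{AF}, $E^+$ embeds into a unital simple AF-algebra, whatever sequence was
chosen. By \ref{cross}, so does $E^+\rtimes G$ for every action of a countable
torsion free amenable group which preserves a faithful amenable trace.
\end{exm}

\begin{thebibliography}{CEO}

\bibitem[BR]{BR} J. Berstel and C. Reutenauer, {\em Noncommutative rational
series with applications}, Cambridge Univ. Press, 2011.

\bibitem[BK]{BK} B. Blackadar and E. Kirchberg, {\em Generalized inductive
limits of finite-dimensional $C^*$-algebras}, Math. Ann. {\bf 307} (1997).

\bibitem[BL]{BL} D. Blecher and C. Le Merdy, {\em Operator algebras and their
modules}, Oxford Univ. Press, 2004.

\bibitem[BH]{BH} J. Bradd and N. Higson, {\em Novodvorskii's theorem and the Oka
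principle}, arXiv:2010.09428.

\bibitem[Br1]{Br1} N. Brown, {\em AF embeddability of crossed products of AF
algebras by the integers}, J. Funct. Anal. {\bf 160} (1998).

\bibitem[Br2]{Br2} N. Brown, {\em Invariant means and finite representation
theory of $C^*$-algebras}, Mem. Amer. Math. Soc. {\bf 184} (2006).

\bibitem[BO]{BO} N. Brown and N. Ozawa, {\em $C^*$-algebras and
finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem[CEO]{CEO} J. Chabert, S. Echterhoff and H. Oyono-Oyono, {\em Going-down
functors, the K\"unneth formula, and the Baum--Connes conjecture}, Geom. Funct.
Anal. {\bf 14} (2004).

\bibitem[CH]{CH} A. Connes and N. Higson, {\em D\'eformations, morphismes
asymptotiques et $K$-th\'eorie bivariante}, C. R. Acad. Sci. Paris {\bf 311}
(1990).

\bibitem[Da]{Da} M. Dadarlat, {\em Some remarks on the universal coefficient
theorem in $KK$-theory}, Math. Scand. {\bf 93} (2003).

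\bibitem[Ga1]{Ga1} J. Gabe, {\em Quasidiagonal traces on exact $C^*$-algebras},
J. Funct. Anal. {\bf 272} (2017).

\bibitem[Ga2]{Ga2} J. Gabe, {\em Lifting theorems for completely positive maps},
J. Noncommut. Geom. {\bf 16} (2022).

\bibitem[HK]{HK} N. Higson and G. Kasparov, {\em $E$-theory and $KK$-theory for
groups which act properly and isometrically on Hilbert space}, Invent. Math.
{\bf 144} (2001).

\bibitem[KP]{KP} J. Kaminker and I. Putnam, {\em $K$-theoretic duality for
shifts of finite type}, Comm. Math. Phys. {\bf 187} (1997).

\bibitem[KPh]{KPh} E. Kirchberg and N. C. Phillips, {\em Embedding of exact
$C^*$-algebras in the Cuntz algebra $\mathcal O_2$}, J. Reine Angew. Math.
{\bf 525} (2000).

\bibitem[KW]{KW} E. Kirchberg and S. Wassermann, {\em $C^*$-algebras generated
by operator systems}, J. Funct. Anal. {\bf 155} (1998).

\bibitem[La]{La} V. Lafforgue, {\em La conjecture de Baum--Connes \`a
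coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. {\bf 6}
(2012).

\bibitem[Li]{Li} H. Lin, {\em AF-embedding of crossed products of AH-algebras by
$\Z$ and asymptotic AF-embedding}, Indiana Univ. Math. J. {\bf 57} (2008).

\bibitem[Ma]{Ma} H. Matui, {\em AF embeddability of crossed products of AT
algebras by the integers and its application}, J. Funct. Anal. {\bf 192} (2002).

\bibitem[Oz]{Oz} N. Ozawa, {\em Amenable actions and exactness for discrete
groups}, C. R. Acad. Sci. Paris {\bf 330} (2000).

\bibitem[Pi]{Pi} M. Pimsner, {\em Embedding some transformation group
$C^*$-algebras into AF-algebras}, Ergodic Theory Dynam. Systems {\bf 3} (1983).

\bibitem[RS]{RS} J. Rosenberg and C. Schochet, {\em The K\"unneth theorem and
the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke
Math. J. {\bf 55} (1987).

\bibitem[Sc1]{Sc1} C. Schafhauser, {\em A new proof of the
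Tikuisis--White--Winter theorem}, J. Reine Angew. Math. {\bf 759} (2020).

\bibitem[Sc2]{Sc2} C. Schafhauser, {\em Subalgebras of simple AF-algebras}, Ann.
of Math. {\bf 192} (2020).

\bibitem[Sc3]{Sc3} C. Schafhauser, {\em On the AF embedding problem},
arXiv:2611.27471.

\bibitem[STW]{STW} C. Schafhauser, A. Tikuisis and S. White, {\em Nuclear
$C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem[Sch]{Sch} C. Schochet, {\em Topological methods for $C^*$-algebras II:
geometric resolutions and the K\"unneth formula}, Pacific J. Math. {\bf 98}
(1982).

\bibitem[Sk]{Sk} G. Skandalis, {\em Une notion de nucl\'earit\'e en
$K$-th\'eorie (d'apr\`es J. Cuntz)}, $K$-Theory {\bf 1} (1988).

\bibitem[TWW]{TWW} A. Tikuisis, S. White and W. Winter, {\em Quasidiagonality of
nuclear $C^*$-algebras}, Ann. of Math. {\bf 185} (2017).

\bibitem[Tu]{Tu} J.-L. Tu, {\em The gamma element for groups which admit a
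uniform embedding into Hilbert space}, Oper. Theory Adv. Appl. {\bf 153},
Birkh\"auser, 2005.

\bibitem[Vo]{Vo} D. Voiculescu, {\em A note on quasi-diagonal $C^*$-algebras and
homotopy}, Duke Math. J. {\bf 62} (1991).

\bibitem[WY]{WY} R. Willett and G. Yu, {\em The universal coefficient theorem
for $C^*$-algebras with finite complexity}, Mem. Eur. Math. Soc., 2024.

\end{thebibliography}
\end{document}
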